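\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,dsfont,geometry,hyperref}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\N{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\1{{\mathds 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=4pt

\title[Derivation of the Vlasov--Poisson--Boltzmann system]
{On the derivation of the Vlasov--Poisson--Boltzmann system from hard spheres with a self-consistent field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Vlasov--Boltzmann equation, including the Vlasov--Poisson--Boltzmann system, from three-dimensional hard spheres moving in the field that they generate. The limit is taken in the Boltzmann--Grad scaling and holds for short times, with an explicit rate. We treat two particle systems. In the first, the Coulomb force is regularized on a space-time grid of polynomially small mesh. This dynamics is deterministic, reversible and volume preserving, and has no external force. In the second, the spheres obey Newton's equations in continuous time with a smooth or mollified pair potential, and the limit holds for almost every external field. The main tool is a weighted $L^\infty$ bound on collision clusters in an arbitrary bounded force field, obtained by a regrouping of their histories that resembles the Klainerman--Machedon board game. The resulting concentration estimate is strong enough to hold simultaneously for all the fields that the gas can produce on the grid.
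\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the microscopic origin of the Vlasov--Boltzmann equation
\begin{equation*}
\partial_t f+v\cdot\nabla_x f+(K*\rho)\cdot\nabla_v f=Q(f,f),\qquad \rho=\int f\,dv
\end{equation*}
(see Section \ref{ssec:VB} for details). It describes a dilute gas whose particles collide and also exert weak long range forces on one another. When $K$ is the Coulomb or the Newton field, it is the Vlasov--Poisson--Boltzmann system, whose Cauchy problem has a large literature, see e.g. \cite{Lions,Guo}.

Each of the two nonlinear terms has been derived in the absence of the other. The collision term was obtained from hard spheres by Lanford \cite{Lanford} for short times, see also \cite{King,GSRT}. Deng, Hani and Ma \cite{DHM} extended the derivation to the lifespan of regular solutions, and this has since been done for short range potentials \cite{DJW,OAI}. The force term was obtained for smooth $K$ by Braun--Hepp \cite{BH} and Dobrushin \cite{Dob}. The Coulomb force with a vanishing cut-off was treated by Hauray--Jabin \cite{HJ} and Lazarovici--Pickl \cite{LP}, and earlier in the analysis of particle methods, see e.g. \cite{CR}.

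For the two terms together there is a formal derivation by Bastea, Esposito, Lebowitz and Marra \cite{BELM}. We know of no rigorous derivation from hard sphere collisions, for any regularization of the force or on any time interval. The nearest results concern fixed obstacles: Desvillettes--Ricci \cite{DR} studied a Lorentz gas in a given field, and Castorrini \cite{Cas} a Lorentz gas coupled through a thermostat.

The two theories do not simply add up. Mean field arguments need trajectories that are stable under small changes of the force. Lanford's argument needs the past of a particle to involve few other particles. In a gas of $N$ spheres of diameter $\eps$, each particle changes the force on all the others by $1/N$, and each collision magnifies an error by about $1/\eps$. Hence one expects that removing a single particle changes the collision partners of a positive fraction of the gas, and both properties are lost.

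One step of our approach parallels the work of Ampatzoglou, Miller, Pavlovi\'c and Taskovi\'c \cite{AMPT} on uniqueness for the Boltzmann hierarchy. They use the board game of Klainerman and Machedon \cite{KM} to merge histories that differ only in the order of their collisions. The time variables are then unconstrained, and a single weighted $L^\infty$ estimate is iterated. Our sum over trees has a similar structure and does not require any symmetry of the flow, which makes it suitable for clusters of real trajectories in a force field.

\subsection*{The results in brief}
We first study the gas in a field that is prescribed in advance, and then let the gas choose the field.

\subsubsection*{(i) Concentration via a sum over trees}
In any bounded prescribed field, the empirical measure is close to its mean outside an event of exponentially small probability. Without a field, such estimates are due to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS22,BGSS23}, and we borrow their description of the system as a gas of clusters. They bound the clusters by translating them rigidly, which a force field does not allow. We prove an $L^\infty$ bound instead, by a recursion that runs alternately forward and backward in time and uses only Liouville's theorem.

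\subsubsection*{(ii) Stability}
The mean density differs from the solution of the kinetic equation by at most a constant times $\eps+\int\|E-\bar E\|_\infty dt$, where $E$ is the prescribed field and $\bar E$ is the field of the solution. No bound on derivatives of $E$ is used. The linear dependence on $E-\bar E$ is what later closes the argument.

\subsubsection*{(iii) The self-consistent field}
If the charge is read on a space-time grid, the gas can produce only $e^{o(N)}$ different fields, so (i) holds for all of them at once. This gives Theorem \ref{thm:grid}. In continuous time the counting is replaced by Girsanov's theorem, applied to the external field. This gives Theorem \ref{thm:newton}. We never compare two hard sphere trajectories in this step. Both devices are known elsewhere: the first is the description length argument of adaptive statistics \cite{Dwork}, and the second is standard for interacting diffusions \cite{DG}.

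\subsection*{Future directions}
Two questions are not settled here. First, we do not treat Newton's equations in continuous time with the external field exactly zero. We need either the grid or a generic external field, although the latter may vanish in the limit. Second, our time interval is short, like Lanford's, and we do not reach the long times that are known for $K=0$.

\subsection*{Organization of the paper}
Section \ref{sec:main} introduces the models and states the results. Sections \ref{sec:conc} and \ref{sec:stab} prove concentration and stability in a prescribed field. Section \ref{sec:der} deduces the main theorems. The Appendix constructs the solution of the kinetic equation and the particle flow.

\section{Notation and main results}\label{sec:main}

\subsection{The Vlasov--Boltzmann equation}\label{ssec:VB}
Let $\T^3=\R^3/\mathbb Z^3$, $z=(x,v)\in\T^3\times\R^3$ and $\jb v=(1+|v|^2)^{1/2}$. For $x\in\T^3$, $|x|$ is the distance to the origin. Given an external field $\xi(t,x)$, we consider
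\begin{equation}\label{VB}
\partial_t f+v\cdot\nabla_x f+\bar E\cdot\nabla_v f=Q(f,f),\qquad \bar E=\xi+K*\rho,\qquad f(0)=f_0,
\end{equation}
where $\rho=\int f\,dv$ and
\begin{gather}
Q(f,g)(x,v)=\int_{\mathbb S^2\times\R^3}\big(\nu\cdot(u-v)\big)_+\big[f(x,v')g(x,u')-f(x,v)g(x,u)\big]\,d\nu\,du,\nonumber\\
v'=v+\big(\nu\cdot(u-v)\big)\nu,\qquad u'=u-\big(\nu\cdot(u-v)\big)\nu.\label{scat}
\end{gather}
Fix $A,\beta>0$. We assume that $f_0$ is a $C^1$ probability density and that
\begin{equation}\label{data}
|f_0|+|\nabla_{x,v}f_0|\le Ae^{-\beta|v|^2},\qquad \|K\|_{L^1(\T^3)}\le A.
\end{equation}
We call $\xi$ \emph{admissible} if it is continuous on $[0,1]\times\T^3$ and $\sup_t\|\xi(t)\|_{W^{1,\infty}}\le A$.

Constants $C,c>0$ depend only on $A$ and $\beta$. The time $T\in(0,1]$ is chosen small in terms of $A$ and $\beta$, and the constants are unchanged when $T$ is decreased. By Lemma \ref{lem:lwp}, for each admissible $\xi$ equation \eqref{VB} has a solution $f=f^\xi$ on $[0,T]$ with
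\begin{equation}\label{fbound}
|f|+|\nabla_{x,v}f|\le Ce^{-\beta|v|^2/2},\qquad \sup_{t\le T}\|\bar E(t)\|_{W^{1,\infty}}\le L,
\end{equation}
where $L=L(A,\beta)$. We set $M=L+1$ and require
\begin{equation}\label{smallT}
MT\le1,\qquad LT^2\le1/8.
\end{equation}

\subsection{The hard sphere gas}
The spheres have diameter $\eps$ and collide according to \eqref{scat}, with $\nu$ along the line of centers. We put $N=\eps^{-2}$. A configuration of $n$ spheres is a point $Z=(X,V)$ of
\[
\mathcal D_n=\{Z:\ |x_i-x_j|\ge\eps\text{ for }i\ne j\},
\]
and $|V|^2=\sum_i|v_i|^2$. The initial configuration has the grand canonical law
\begin{equation}\label{gc}
\frac1{\mathcal Z}\frac{N^n}{n!}\,\1_{\mathcal D_n}f_0^{\otimes n}\,dZ,\qquad n\ge0.
\end{equation}
Note that $n\le C\eps^{-3}$. The empirical measure is $\mu_t=N^{-1}\sum_i\delta_{z_i(t)}$, and $\rho_N(t)$ is its spatial marginal.

A trajectory is \emph{regular} if it has finitely many contacts, all of which are non-grazing binary collisions at distinct times. Without forces, almost every trajectory is regular and the flow preserves Lebesgue measure \cite{Alex}. The same then holds if the flow is interrupted at fixed times by \emph{kicks} $(X,V)\mapsto(X,V+G(X))$ with $G$ bounded and Borel. In that case regularity also excludes collisions at kick times. Continuous forces are covered by Lemma \ref{lem:flow}.

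\subsection{Main results}
Our first system uses the particle-in-cell regularization \cite{HE}. Let $h\in(0,1]$ and $1/r\in\{2,3,\dots\}$. Divide $\T^3$ into cubes of side $r$, and let $[x]$ be the center of the cube containing $x$. The spheres follow the hard sphere flow, and at the times $h,2h,\dots$ they receive the kicks
\begin{equation}\label{pic}
v_i\longmapsto v_i+\frac hN\sum_jK\big([x_i]-[x_j]\big),\qquad K(0):=0.
\end{equation}
This dynamics is deterministic, time reversible and volume preserving. It conserves momentum when $K$ is odd.

\begin{theorem}\label{thm:grid}
Assume \eqref{data}, and let $|K(x)|\le A|x|^{-2}$ and $|\nabla K(x)|\le A|x|^{-3}$ for $x\ne0$. Let $f$ solve \eqref{VB} with $\xi=0$, and set
\[
\delta=h+r|\log r|+\frac{\log N}{\sqrt{Nr^5h}}.
\]
If $\eps+\delta\le c$, then for every $t\in[0,T]$ and every Borel function $\varphi$ with $|\varphi|\le1$, the system \eqref{pic} satisfies
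\[
\PP\Big(\Big|\int\varphi\,d\mu_t-\int\varphi f(t)\,dz\Big|>C\delta\Big)\le Ce^{-(\log N)^2}.
\]
\end{theorem}

\begin{remark}
The theorem covers $K=\pm\nabla G$ with $-\Delta G=\delta_0-1$, that is, the Vlasov--Poisson--Boltzmann system with either sign. One may take $r=N^{-a}$ and $h=N^{-b}$ for any $a,b>0$ with $5a+b<1$. If $b>1/2$, a typical sphere moves by a vanishing fraction of its diameter between two kicks. The choice $a=b=1/8$ gives the rate $N^{-1/8}\log N$.
\end{remark}

Our second system is Hamiltonian. Between collisions,
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\xi(t,x_i)+\frac1N\sum_jK_\eps(x_i-x_j),\qquad K_\eps=-\nabla\phi_\eps,
\end{equation}
with $\phi_\eps$ even. We now specify a measure on external fields. Let $\mathcal H$ be the space of gradient fields in $H^3(\T^3;\R^3)$, with its real trigonometric orthonormal basis $(e_m)$. Let $B_m$ be independent Brownian motions started from $0$ at time $-1$, and set
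\[
W(t,x)=\sum_mB_m(t)e_m(x).
\]
Since $\EE|\nabla W(t,x)-\nabla W(s,y)|^2\le C(|t-s|+|x-y|)$ for $s,t\le1$, Kolmogorov's criterion shows that $W$ and $\nabla W$ are almost surely continuous. We take $W$ independent of the initial configuration.

\begin{theorem}\label{thm:newton}
Assume \eqref{data} and $\|K_\eps\|_{L^1}\le A$. Let $\xi=\sigma W$ with $\sigma\in(0,1]$, and set
\[
\kappa=1+\|K_\eps\|_{H^4},\qquad \delta=\|K_\eps-K\|_{L^1}+\frac{\kappa^{3/2}\log N}{\sigma\sqrt N}.
\]
If $\eps+\delta\le c$, then for every $t\in[0,T]$ and every continuous $\varphi$ with $|\varphi|\le1$, the system \eqref{newton} satisfies
\[
\PP\Big(\xi\text{ is admissible and }\Big|\int\varphi\,d\mu_t-\int\varphi f^\xi(t)\,dz\Big|>C\delta\Big)\le Ce^{-(\log N)^2}.
\]
\end{theorem}

\begin{corollary}\label{cor:ae}
In Theorem \ref{thm:newton}, fix $t\le T$ and let $N\to\infty$ through the integers with $\delta\to0$.
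\begin{itemize}
\item[(i)] If $\sigma$ is fixed, then for almost every admissible $\xi$ we have $\mu_t\to f^\xi(t)$ weakly, in probability with respect to the initial configuration alone.
\item[(ii)] If $\sigma\to0$, then $\mu_t$ converges weakly in probability to the solution $f^0(t)$ without external field.
\end{itemize}
\end{corollary}

\begin{remark}
If $K=-\nabla\phi\in H^4$ with $\phi$ even, one takes $K_\eps=K$. Then (i) concerns Newton's equations with two potentials that do not depend on $N$. Almost every path is admissible once $A$ is large enough. For the Coulomb field mollified at scale $N^{-a}$ we have $\kappa\lesssim N^{9a/2}$, so (i) applies when $0<a<2/27$.
\end{remark}

Both theorems rest on a result for fields that do not depend on the configuration.

\begin{definition}[Prescribed fields]\label{def:field}
A prescribed field $E$ is one of the following:
\begin{itemize}
\item[(a)] a step $h\in(0,1]$ and Borel maps $E_q:\T^3\to\R^3$ with $|E_q|\le M$, acting by the kicks $v_i\mapsto v_i+hE_q(x_i)$ at the times $qh$, $q\ge1$;
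\item[(b)] a continuous field $E(t,x)$, uniformly Lipschitz in $x$, with $|E|\le M$, acting by $\dot v_i=E(t,x_i)$.
\end{itemize}
Given an admissible $\xi$, put $\bar E_q=h^{-1}\int_{(q-1)h}^{qh}\bar E(s)\,ds$ and define, respectively,
\[
\eta(t)=\eps+h+h\sum_{qh\le t}\|E_q-\bar E_q\|_\infty,\qquad \eta(t)=\eps+\int_0^t\|E(s)-\bar E(s)\|_\infty\,ds.
\]
The norm of a field is its supremum over all points. We write $\mu^E_t$ for the empirical measure in the field $E$, $F^E(t)$ for the density of $\EE\mu_t^E$, and $\rho_N^E$, $\rho^E$ for their spatial marginals.
\end{definition}

\begin{theorem}\label{thm:field}
Assume \eqref{data} and $\eps\le c$. Let $E$ be a prescribed field and $t\le T$.
\begin{itemize}
\item[(i)] Let $\varphi$ be bounded and Borel (continuous in case (b)), and put $\|\varphi\|_*=\int|\varphi|e^{-\beta|v|^2/8}dz$. For all $y>0$,
\[
\PP\Big(\Big|\int\varphi\,d\mu^E_t-\int\varphi F^E(t)\,dz\Big|>y\Big)\le2\exp\Big(-\frac{cNy^2}{\|\varphi\|_\infty(\|\varphi\|_*+y)}\Big).
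\]
\item[(ii)] For every admissible $\xi$ and almost every $z$,
\[
|F^E(t,z)-f^\xi(t,z)|\le C\eta(t)e^{-c|v|^2}.
\]
\end{itemize}
\end{theorem}

\section{Concentration in a prescribed field}\label{sec:conc}

In this section we prove Theorem \ref{thm:field}(i) in case (a). We describe how to split a cluster, then sum over the splittings, and finally insert the result in a cluster expansion. By \eqref{smallT}, the total impulse that the field gives to a particle is at most $1$. Hence an isolated group of $n$ spheres satisfies
\begin{equation}\label{impulse}
\big||V(s)|-|V(s')|\big|\le\sqrt n,\qquad s,s'\in[0,T].
\end{equation}

\subsection{A priori estimates for clusters}
Let $S$ be a finite set of labels, $a\in S$, $I\subset[0,T]$ a compact interval, and $s\in I$. Fix the state $z$ of particle $a$ at time $s$. We denote by $\Omega(S,I,a,s,z)$ the set of states $Z_{S\setminus a}$ at time $s$ for which the trajectory of the isolated group $S$ on $I$ is regular, has no contact at time $s$, and has a connected collision graph. We call $(a,s)$ the \emph{root}.

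\begin{definition}[Splitting]\label{def:split}
For $\tau\in I$ put $J_\tau=[\tau,s]$ if $\tau\le s$, and $J_\tau=[\min I,\tau]$ if $\tau>s$. These intervals are nested. Let $|S|\ge2$, and take the smallest $J_\tau$ on which the collision graph is connected. At time $\tau$, a collision of two particles $i,j$ joins a component $S'\ni a,i$ to a component $S''\ni j$. On $J_\tau$ we regard $S'$ and $S''$ as isolated groups, with roots $(a,s)$ and $(j,\tau)$, and split them in the same way.

In the end each label $j$ has been a root, at a single time $s_j$. We write $u_j$ for its velocity at that time in the isolated group of which it is the root, and $U=(u_j)_{j\in S}$. In particular $u_a$ is the velocity in $z$.
\end{definition}

The direction of time can reverse at each splitting, so \eqref{impulse} cannot be applied step by step without loss. The next lemma shows that the work of the field does not accumulate.

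\begin{lemma}\label{lem:energy}
Let $n=|S|$ and $Y=\sup_{\tau\in I}|V(\tau)|$. Then $\big|Y-|U|\big|\le2\sqrt n$.
\end{lemma}

\begin{proof}
Let $w_j(\tau)$ be the sum of the increments of $|v_j|^2$ caused by the kicks in $I$ up to time $\tau$. We claim that
\begin{equation}\label{work}
\sum_{j\in S}\big(|v_j(\tau)|^2-w_j(\tau)\big)=\sum_{j\in S}\big(|u_j|^2-w_j(s_j)\big),\qquad\tau\in I.
\end{equation}
The left side is constant on $I$, because collisions conserve energy. This proves the claim for $n=1$. For $n\ge2$, evaluate the left side in the interior of the interval used in the splitting, and add the identities for $S'$ and $S''$. These are unaffected by adding a constant to each $w_j$, so \eqref{work} follows by induction.

At one kick, the absolute increments of the $|v_j|^2$ add up to at most $2Mh\sqrt n\,Y$. There are at most $T/h$ kicks. Thus \eqref{work} and \eqref{smallT} give $|Y^2-|U|^2|\le2\sqrt n\,Y$, and we divide by $Y+|U|$.
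\end{proof}

Applied to $S'$, the lemma gives
\[
\sum_{i\in S'}|v_i(\tau)|\le|S'|^{1/2}\Big(\sum_{i\in S'}|u_i|^2\Big)^{1/2}+2|S'|\le3\sum_{i\in S'}\jb{u_i}^2.
\]
We therefore have the basic estimate
\begin{equation}\label{onestep}
\sum_{i\in S'}\int_{\mathbb S^2}\big|\nu\cdot(u_j-v_i(\tau))\big|\,d\nu\le16\pi\sum_{i\in S'}\jb{u_i}^2\jb{u_j}.
\end{equation}
Its right side does not depend on any collision time.

\subsection{Regrouping the histories into trees}
For a tree with vertex set $S$, orient the edges away from $a$. Define
\[
\mathcal T_{S,a}(U)=\sum_{\text{trees on }S}\ \prod_{i\to j}\jb{u_i}^2\jb{u_j}.
\]
Iterating \eqref{onestep} produces such a tree, together with an order in which its edges are removed. As in \cite{KM,AMPT}, we merge the histories that differ only in this order. Their time integrals then add up to the volume of the full cube $I^{n-1}$.

\begin{proposition}[Sum over trees]\label{prop:trees}
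For every $z$ and every Borel function $G\ge0$,
\begin{equation}\label{trees}
\int_{\Omega(S,I,a,s,z)}G(U)\,dZ_{S\setminus a}\le\big(16\pi\eps^2|I|\big)^{n-1}\int G(U)\,\mathcal T_{S,a}(U)\,dU_{S\setminus a}.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Fix $S',S'',i,j$ and the trajectory of the isolated group $S'$. The flow of the isolated group $S''$ preserves Lebesgue measure. Hence its trajectories on which $x_j(\tau)=x_i(\tau)+\eps\nu$ can be parametrized at the time $\tau$, with the flux measure
\[
\eps^2\big|\nu\cdot(u_j-v_i(\tau))\big|\,d\tau\,d\nu\,du_j\,dZ_{S''\setminus j}.
\]
We drop all the constraints other than the connectedness of $S'$ and $S''$ on $J_\tau$. The left side of \eqref{trees} is then at most
\[
\sum_{S',S'',j}\int_Id\tau\int_{\Omega'}dZ_{S'\setminus a}\sum_{i\in S'}\int\eps^2\big|\nu\cdot(u_j-v_i(\tau))\big|\,d\nu\,du_j\int_{\Omega''}G(U)\,dZ_{S''\setminus j},
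\]
where $\Omega'=\Omega(S',J_\tau,a,s,z)$ and $\Omega''=\Omega\big(S'',J_\tau,j,\tau,(x_i(\tau)+\eps\nu,u_j)\big)$.

Apply the induction hypothesis to $\Omega''$. The bound is uniform in the position of the root, so it does not depend on $i$ or $\nu$. Next apply \eqref{onestep}, and then the induction hypothesis to $\Omega'$. We obtain
\[
(16\pi\eps^2)^{n-1}\int_I|J_\tau|^{n-2}d\tau\int G(U)\sum_{S',S'',i,j}\jb{u_i}^2\jb{u_j}\,\mathcal T_{S',a}\mathcal T_{S'',j}\,dU_{S\setminus a}.
\]
Each tree on $S$ appears once for each of its edges, so the inner sum is $(n-1)\mathcal T_{S,a}$. The map $\tau\mapsto|J_\tau|$ carries Lebesgue measure on $I$ to Lebesgue measure on $[0,|I|]$. Thus the time integral is $|I|^{n-1}/(n-1)$, and \eqref{trees} follows.
\end{proof}

Fix $t\le T$. A \emph{cluster} $\gamma$ is a regular trajectory of $|\gamma|\ge1$ isolated spheres on $[0,t]$ with a connected collision graph. We identify it with its initial state, and set
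\[
\mathsf m(d\gamma)=\sum_{n\ge1}\frac{N^n}{n!}\1_{\text{cluster}}\,f_0^{\otimes n}\,dZ,\qquad \mathsf a(\gamma)=|\gamma|+\frac\beta2|V(0)|^2.
\]

\begin{corollary}[Weighted $L^\infty$ bound]\label{cor:density}
For all $s\in[0,t]$ and all Borel functions $g\ge0$,
\begin{equation}\label{density}
\int\sum_{i\in\gamma}g(z_i(s))\,e^{|\gamma|+\mathsf a(\gamma)}\,\mathsf m(d\gamma)\le CN\|g\|_*.
\end{equation}
\end{corollary}

\begin{proof}
By symmetry we may take $i=1$ and replace $n!$ by $(n-1)!$. We change variables to the states at time $s$, and use the root $(1,s)$ and $I=[0,t]$. By \eqref{impulse} and Lemma \ref{lem:energy}, $|V(0)|^2\ge|U|^2/2-9n$. Hence
\[
f_0^{\otimes n}e^{|\gamma|+\mathsf a(\gamma)}\le C^ne^{-\beta|U|^2/4}.
\]
For $n\ge2$, Cayley's formula states that $\sum_{\text{trees}}\prod_{i\to j}p_i=p_1(\sum_ip_i)^{n-2}$. Therefore
\[
\mathcal T_{S,1}(U)\le(n+|U|^2)^{n-1}\prod_{j\ge2}\jb{u_j}\le C^n(n-1)!\,e^{\beta|U|^2/8}\prod_{j\ge2}\jb{u_j}.
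\]
By Proposition \ref{prop:trees}, the left side of \eqref{density} is at most $\sum_nC^nN^n(\eps^2T)^{n-1}\|g\|_*$. Since $N\eps^2=1$, the claim follows for small $T$.
\end{proof}

\subsection{Combining the estimates in a cluster expansion}
We use the following case of \cite[Theorem 1]{Ue}.

\begin{proposition}[Cluster expansion]\label{prop:KP}
Let $\mathsf n$ be a finite complex measure, $\sim$ a symmetric measurable relation, and $\mathsf a\ge0$ a measurable function. Assume that $\int e^{\mathsf a}d|\mathsf n|<\infty$ and
\begin{equation}\label{KP}
\int_{\gamma'\sim\gamma}e^{\mathsf a(\gamma')}|\mathsf n|(d\gamma')\le\mathsf a(\gamma)\qquad\text{for all }\gamma.
\end{equation}
Then
\[
\sum_{k\ge0}\frac1{k!}\int\prod_{i<j}\1_{\gamma_i\not\sim\gamma_j}\,d\mathsf n^{\otimes k}=\exp\Big(\sum_{k\ge1}\int\Phi_k\,d\mathsf n^{\otimes k}\Big),
\]
where the symmetric functions $\Phi_k$ depend only on the relation $\sim$ and satisfy
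\[
\sum_{k\ge1}k\int|\Phi_k(\gamma,\gamma_2,\dots,\gamma_k)|\,|\mathsf n|(d\gamma_2)\cdots|\mathsf n|(d\gamma_k)\le e^{\mathsf a(\gamma)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:field}(i) in case (a)]
Write $\gamma\sim\gamma'$ if a particle of $\gamma$ and a particle of $\gamma'$ are within distance $\eps$ at some time in $[0,t]$. We first check \eqref{KP} for the measure $e^{|\gamma|}\mathsf m$. Let $x(s)$ be a Lipschitz curve. Differentiating $\min\{1,(2-|x(s)|/\eps)_+\}$, we get
\[
\1_{\min_{[0,t]}|x|\le\eps}\le\1_{|x(0)|\le2\eps}+\frac1\eps\int_0^t|\dot x(s)|\,\1_{|x(s)|\le2\eps}\,ds.
\]
Apply this to the relative position of each pair in $\gamma\times\gamma'$, and integrate in $\gamma'$ using \eqref{density}. The left side of \eqref{KP} is at most
\[
CN\sum_{i\in\gamma}\Big(\eps^3+\eps^2\int_0^t\jb{v_i(s)}\,ds\Big)\le C(\eps+T)\big(|\gamma|+|V(0)|^2\big),
\]
by \eqref{impulse}. This is at most $\mathsf a(\gamma)$ for small $\eps$ and $T$. The integrability condition is \eqref{density} with $g=1$.

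Let $\varphi(\gamma)=\sum_{i\in\gamma}\varphi(z_i(t))$. For complex $\theta$ with $|\theta|\le1/\|\varphi\|_\infty$, put $\mathsf n_\theta=e^{\theta\varphi(\gamma)}\mathsf m$, so that $|\mathsf n_\theta|\le e^{|\gamma|}\mathsf m$. Almost every trajectory of the gas splits in a unique way into pairwise unrelated clusters. Conversely, a family of unrelated clusters is a trajectory of the gas. Thus
\[
\mathcal Z\,\EE\exp\Big(\theta N\int\varphi\,d\mu_t^E\Big)=\sum_{k\ge0}\frac1{k!}\int\prod_{i<j}\1_{\gamma_i\not\sim\gamma_j}\,d\mathsf n_\theta^{\otimes k}.
\]
By Proposition \ref{prop:KP}, the logarithm $\Lambda(\theta)$ of this expectation is analytic for $|\theta|<1/\|\varphi\|_\infty$. Differentiating the series and using \eqref{density}, we find
\[
|\Lambda'(\theta)|\le\int|\varphi(\gamma)|\,e^{|\gamma|+\mathsf a(\gamma)}\,\mathsf m(d\gamma)\le CN\|\varphi\|_*.
\]
Cauchy's estimate gives $|\Lambda''(\theta)|\le CN\|\varphi\|_*\|\varphi\|_\infty$ for $|\theta|\le1/(2\|\varphi\|_\infty)$. Since $\Lambda'(0)=N\int\varphi F^E(t)$, the exponential Chebyshev inequality with
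\[
\theta=\pm\frac{cy}{\|\varphi\|_\infty(\|\varphi\|_*+y)}
\]
completes the proof.
\end{proof}

\section{Stability with respect to the field}\label{sec:stab}

We now prove Theorem \ref{thm:field}(ii). We work in case (a) until Section \ref{ssec:cont}. We fix $t\le T$ and write $\eta=\eta(t)$, so that $\eps\le\eta\le C$. A \emph{characteristic} is a solution of $\ddot x=\bar E(s,x)$.

Consider a single kicked particle with velocity $v$ at some time in $[0,t]$. Its kick $hE_q(x(qh))$ differs from $\int_{(q-1)h}^{qh}\bar E(s,x(s))\,ds$ by at most $h\|E_q-\bar E_q\|_\infty+Ch^2\jb v$. By Gronwall's lemma, its trajectory $z$ and the characteristic $\bar z$ through the same state satisfy
\begin{equation}\label{shadow}
\sup_{s\in[0,t]}|z(s)-\bar z(s)|\le C\jb v\,\eta.
\end{equation}

\subsection{The BBGKY hierarchy}
Let $F^{(k)}(t)$ be the $k$-point correlation function divided by $N^k$, so that $F^{(1)}=F^E$. By \eqref{gc}, $F^{(k)}(0)=\1_{\mathcal D_k}f_0^{\otimes k}P(X)$, where $P(X)$ is the probability that no center lies within $\eps$ of $x_1,\dots,x_k$. In particular $F^{(1)}(0)\le f_0$, and so
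\begin{equation}\label{initial}
0\le1-P(X)\le CkN\eps^3=Ck\eps.
\end{equation}

A \emph{history} with $n$ nodes starts from $Z\in\mathcal D_k$ at time $t$ and follows the kicked hard sphere flow backward. At each of the times $t>t_1>\dots>t_n>0$, a particle $j_\ell$ is selected among those present, and a new one is added at $x_{j_\ell}+\eps\nu_\ell$ with velocity $u_\ell$. Put $b_\ell=\nu_\ell\cdot(u_\ell-v_{j_\ell})$. If $b_\ell>0$, the pair is scattered at once by \eqref{scat}. The \emph{new velocities} of the node are the two scattered velocities if $b_\ell>0$, and $u_\ell$ otherwise. Let
\[
d\lambda=\prod_{\ell=1}^n|b_\ell|\,dt_\ell\,d\nu_\ell\,du_\ell,
\]
with the sum over the $j_\ell$ understood. The iterated Duhamel formula states that, for almost every $Z$,
\begin{equation}\label{series}
F^{(k)}(t,Z)=\sum_{n\ge0}\int\Big(\prod_\ell\operatorname{sgn}b_\ell\Big)F^{(k+n)}(0,Z(0))\,d\lambda.
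\end{equation}
Here $Z(0)$ is the end point of the history, and histories with an overlap or an undefined motion are discarded.

Without kicks, \eqref{series} holds for every symmetric measurable initial density with a Gaussian bound, and it does not depend on the versions of the initial correlation functions. See \cite[Theorem 1]{Sim}, whose proof is written for a box and is the same on the torus, and \cite{GSRT,BGSS23}. A kick acts on each $F^{(k)}$ by composition with a measure preserving map. Composing the formula over the intervals between kicks gives \eqref{series}. From now on we use \eqref{series} to define $F^{(k)}$ at every point of $\mathcal D_k$, and we set $F^{(k)}=0$ elsewhere.

For a history, put $m=k+n$ and $\mathsf e=|V|^2+\sum_\ell|u_\ell|^2$. If we give the particle added at node $\ell$ the constant velocity $u_\ell$ until it appears, the argument for \eqref{impulse} yields
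\begin{equation}\label{histenergy}
|V(s)|\le\sqrt{\mathsf e}+\sqrt m\quad(s\le t),\qquad |V(s)|^2\ge\mathsf e/2-m\quad(s\le t_n).
\end{equation}
Consequently,
\begin{equation}\label{node}
\sum_{j_\ell}|b_\ell|\le m\,(1+|u_\ell|)\big(1+\sqrt{\mathsf e/m}\big).
\end{equation}
We have $(1+\sqrt{\mathsf e/m})^n\le e^{\sqrt{m\mathsf e}}$ and $m^n\le n!\,e^m$. Integrating over the ordered times, we get Lanford's estimate: for every $\alpha>0$,
\begin{equation}\label{lanford}
\int e^{-\alpha\mathsf e}\,d\lambda\le C_\alpha^m\,T^ne^{-\alpha|V|^2/2}.
\end{equation}
In particular, $|F^{(k)}(s,Z)|\le C^ke^{-c|V|^2}$ for all $s\le T$.

\subsection{Recollisions}
A configuration is \emph{free} at time $s$ if its particles, moved backward one by one in the field $E$, stay at mutual distances larger than $\eps$ on $[0,s)$. Take $k=1$ and $Z=(x,v)$. Let $\mathcal B_n$ be the set of histories whose configuration is free after each of the first $n-1$ nodes, but not after the last one. We include those that overlap at the last node.

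\begin{proposition}\label{prop:recoll}
For every $\alpha>0$ and $n\ge1$,
\[
\int_{\mathcal B_n}e^{-\alpha\mathsf e}\,d\lambda\le\eta\,C_\alpha^n\,T^{n-1}e^{-\alpha|v|^2/8}.
\]
\end{proposition}

\begin{proof}
Fix an integer $R\ge1$ and consider the histories with $R-1\le\sqrt{\mathsf e}<R$. All the speeds below, including those of the characteristics, are at most $R'=R+\sqrt m+1$. In this proof, $\lesssim$ hides a factor $CR'^{\,C}$. Note that $m\lesssim1$. We lift the trajectories to $\R^3$, where only $\lesssim1$ lifts of each particle matter. Let $\eta'=CR'\eta$ with $C$ large.

\emph{Step 1: The law of a new velocity.} Let $p$ be a new velocity at a node whose selected particle has velocity $v_j$. For every $g\ge0$,
\begin{equation}\label{carleman}
\int_{|u_\ell|\le R}|b_\ell|\,g(p)\,d\nu_\ell\,du_\ell\lesssim\int_{|p|\le2R'}\frac{g(p)}{|p-v_j|}\,dp.
\end{equation}
This is clear if $p=u_\ell$. If $p=v_j+b_\ell\nu_\ell$, it follows from $b_\ell\,db_\ell\,d\nu_\ell=dp/|p-v_j|$. In the remaining case $p-v_j$ is the projection of $u_\ell-v_j$ on $\nu_\ell^\perp$, and we use
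\[
\int_{\mathbb S^2}\int_{\nu^\perp}g(v_j+w)\,dw\,d\nu=2\pi\int_{\R^3}\frac{g(v_j+w)}{|w|}\,dw.
\]
By rearrangement, the event $p\in\mathcal S$ has weight $\lesssim|\mathcal S|^{2/3}$.

\emph{Step 2: Pairs of characteristics.} The difference $y$ of two characteristics satisfies $|\ddot y|\le L|y|$. If $y(s_0)=0$, then \eqref{smallT} gives $\sup|\dot y|\le2|\dot y(s_0)|$, and hence
\begin{equation}\label{ode1}
|\dot y(s)-\dot y(s_0)|\le L|s-s_0|^2|\dot y(s_0)|\le\tfrac18|\dot y(s_0)|.
\end{equation}
In general, the oscillation of $\dot y$ on $[0,T]$ is at most $LT(|y(s)|+T\sup|\dot y|)$, for any $s$. Comparing $\dot y$ with its mean between $s$ and $s'$, we get
\begin{equation}\label{ode2}
|s-s'|\sup|\dot y|\le3\big(|y(s)|+|y(s')|\big).
\end{equation}

\emph{Step 3: The last node.} Fix the first $n-1$ nodes and put $j=j_n$. The configuration can cease to be free in three ways.

\emph{Case 1: a particle with a new velocity $p$ meets a lift of an older particle $a\ne j$.} Let $\ell<n$ be the last node at which $a$ or $j$ received a new velocity. It exists because $k=1$. Let $\bar x_a,\bar x_j$ be the characteristics that have the states of $a,j$ just after node $\ell$. Put $y=\bar x_j-\bar x_a$ and $d=|y(t_n)|$. Let $x(s;p)$ be the characteristic with state $(\bar x_j(t_n),p)$ at time $t_n$. By \eqref{shadow}, $|x(s;p)-\bar x_a(s)|\le\eta'$ for some $s\le t_n$.

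Suppose that $d\ge4\eta'$. Then this distance is at most $2\eta'$ during a time at least $\eta'/(2R')$, and only when $\tau=t_n-s\ge d/(4R')$. By \eqref{ode1}, $|x(s;p)-x(s;\tilde p)|\ge\tau|p-\tilde p|/2$. By Fubini's theorem, the set of possible $p$ has measure
\begin{equation}\label{aim}
\lesssim\frac1{\eta'}\int_{d/(4R')}^\infty\Big(\frac{\eta'}\tau\Big)^3d\tau\lesssim\frac{\eta^2}{d^2}.
\end{equation}
By Step 1, the weight at fixed $t_n$ is $\lesssim\min\{1,\eta/d\}^{4/3}$. This bound is trivially true also for $d<4\eta'$. By \eqref{ode2}, $|\{s:|y(s)|\le\varrho\}|\le6\varrho/|\dot y(t_\ell)|$ for every $\varrho>0$. Since $4/3>1$, the integral over $t_n$ is $\lesssim\eta/|\dot y(t_\ell)|$.

\emph{Case 2: the two particles of the node meet again, in different lifts.} Fix $t_n$, $\nu_n$ and the sign of $b_n$. The two velocities after the node are $1$-Lipschitz functions of $u_n$, and their difference is an isometric function of $u_n$. Consider the characteristics issued from $x_j(t_n)$ with these velocities. By \eqref{ode1}, the map from $u_n$ to their difference at time $t_n-\tau$ multiplies distances by at least $\tau/2$. This difference must come within $\eta'$ of a nonzero point of $\mathbb Z^3$. The computation \eqref{aim}, with $d\ge1$, gives a weight $\lesssim\eta^2\lesssim\eta$.

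\emph{Case 3: the two particles of the node meet again, in the same lift.} Let $y(\tau)$ be their relative position at time $t_n-\tau$. Then $y(0)=\eps\nu_n$, and $w=\dot y(0)$ satisfies $\nu_n\cdot w=|b_n|$. Compare with the two characteristics of Case 2. By \eqref{shadow} and \eqref{ode1},
\[
|y(\tau)-\eps\nu_n-\tau w|\le\tau\big(\eta'+L\tau^2|w|\big).
\]
Suppose that $|y(\tau)|\le\eps$ for some $\tau>0$. If $|w|\ge4\eta'$, the last inequality gives $\tau|w|\le4\eps$. Its component along $\nu_n$ then gives $|b_n|\le\eta'+4L\eps$. If $|w|<4\eta'$, then $|b_n|<4\eta'$. In both cases the weight is $\lesssim\eta$.

Let $D_\ell$ be the sum of the inverse relative speeds, just after node $\ell$, of the pairs in which at least one velocity is new at that node. We have shown that the integral over the last node is $\lesssim\eta(1+\sum_{\ell<n}D_\ell)$.

\emph{Step 4: The other nodes.} We have $\int_{|u_\ell|\le R}|b_\ell|D_\ell\,d\nu_\ell\,du_\ell\lesssim1$. For the pair that forms the node, this holds because $|b_\ell|$ is at most their relative speed. For the other pairs it follows from \eqref{carleman}, since $|p|^{-1}\in L^2_{\rm loc}(\R^3)$.

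Now use $e^{-\alpha\mathsf e}\le e^{-\alpha(R-1)^2/2}\prod_\ell e^{-\alpha|u_\ell|^2/2}$, and integrate the nodes in the order $n,n-1,\dots,1$. By \eqref{node}, each node not treated above contributes at most $C_\alpha m(1+R/\sqrt m)$. The times $t_1,\dots,t_{n-1}$ contribute $T^{n-1}/(n-1)!$. The total is at most
\[
\eta\,C_\alpha^n\,T^{n-1}R'^{\,C}\,e^{\sqrt mR-\alpha(R-1)^2/2}.
\]
Summing over the integers $R>|v|$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}(ii) in case (a)]
Let $\mathcal C$ be the collision operator of the hierarchy: $\mathcal CG(Z)$ is the sum over $j$ of the integrals, against $b\,d\nu\,du$, of $G$ at the configuration produced by one node. Let $Z$ be free at time $s\le t$, with backward trajectory $Z(\tau)$. Separating the first node in \eqref{series} gives
\[
F^{(k)}(s,Z)=F^{(k)}(0,Z(0))+\int_0^s\mathcal CF^{(k+1)}(\tau,Z(\tau))\,d\tau.
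\]
By \eqref{VB}, $f^{\otimes k}$ satisfies the same identity, with characteristics in place of $Z(\tau)$ and without the shift $\eps\nu$ in $\mathcal C$. By \eqref{fbound}, the functions $f$ and $Q(f,f)$ are Lipschitz in $(x,v)$ with Gaussian bounds. Thus \eqref{shadow} and \eqref{initial} show that $H^{(k)}=F^{(k)}-f^{\otimes k}$ satisfies
\begin{equation}\label{duhamel}
\Big|H^{(k)}(s,Z)-\int_0^s\mathcal CH^{(k+1)}(\tau,Z(\tau))\,d\tau\Big|\le C^k\eta\,e^{-c|V|^2}
\end{equation}
at free configurations. At every configuration, $|H^{(k)}|\le C^ke^{-c|V|^2}$.

A single particle is free. Starting from $H^{(1)}(t,z)$, we iterate \eqref{duhamel} for as long as the configuration is free, and use the crude bound the first time it is not. The remainder after $n$ steps tends to zero by \eqref{lanford}. Using \eqref{histenergy}, we arrive at
\[
|H^{(1)}(t,z)|\le\sum_{n\ge0}C^{n+1}\int\big(\eta+\1_{\mathcal B_n}\big)e^{-c\mathsf e}\,d\lambda,\qquad\mathcal B_0=\emptyset.
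\]
For small $T$, the claim follows from \eqref{lanford} and Proposition \ref{prop:recoll}.
\end{proof}

\subsection{Fields in continuous time}\label{ssec:cont}
\begin{proof}[Proof of Theorem \ref{thm:field} in case (b)]
Fix $\eps$, put $E_q=h^{-1}\int_{(q-1)h}^{qh}E(s)\,ds$, and let $h\to0$ along a sequence. By Lemma \ref{lem:flow}, almost every trajectory in the field $E$ is regular and has no contact at time $t$. For such initial data the kicked trajectories converge at time $t$. Indeed, between collisions this follows from Gronwall's lemma, and each of the finitely many non-grazing collisions is stable under small perturbations. Hence $\int\varphi\,d\mu_t$ converges almost surely and in mean, for every bounded continuous $\varphi$. The estimates of case (a) are uniform in $h$, and $h\sum_{qh\le t}\|E_q-\bar E_q\|_\infty\le\int_0^t\|E-\bar E\|_\infty\,ds$. Both estimates therefore pass to the limit.
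\end{proof}

\section{Derivation of the equation with a self-consistent field}\label{sec:der}

\subsection{The field on a grid}
\begin{proof}[Proof of Theorem \ref{thm:grid}]
Put $k_x(y)=K([x]-[y])$. There are at most $r^{-3}$ distinct functions $k_x$. The assumptions on $K$ give $|k_x(y)|\le C(r+|x-y|)^{-2}$, and $|k_x(y)-K(x-y)|\le Cr|x-y|^{-3}$ for $|x-y|\ge4r$. Hence
\begin{equation}\label{kernel}
\|k_x\|_\infty\le Cr^{-2},\qquad \|k_x\|_{L^1}\le C,\qquad \|k_x-K(x-\cdot)\|_{L^1}\le Cr|\log r|.
\end{equation}

The field in \eqref{pic} is determined by the numbers of particles in the cubes, and these are at most $C\eps^{-3}$. Let $\mathcal E$ be the set of sequences $(E_q)_{qh\le T}$ such that each $E_q$ arises from such a list of numbers and satisfies $|E_q|\le M$. The zero field is an allowed entry. The set $\mathcal E$ is not random, and
\[
\log\#\mathcal E\le Cr^{-3}h^{-1}\log N.
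\]

We run the dynamics in all the fields $E\in\mathcal E$ from the same initial configuration. Let $\mathcal G$ be the event that, for all $E\in\mathcal E$, $qh\le T$ and $x\in\T^3$,
\begin{equation}\label{good}
\Big|\int k_x\,d(\rho_N^E-\rho^E)(qh)\Big|\le C_1\delta,\qquad \Big|\int\varphi\,d\mu_t^E-\int\varphi F^E(t)\,dz\Big|\le C_1\delta.
\end{equation}
Assume $C_1\delta\le1$. By Theorem \ref{thm:field}(i) and \eqref{kernel}, each of these inequalities fails with probability at most
\[
6\exp\big(-cC_1^2N\delta^2r^2\big)\le6\exp\big(-cC_1^2r^{-3}h^{-1}(\log N)^2\big).
\]
We fix $C_1$ so large that the union bound gives $\PP(\mathcal G^c)\le Ce^{-(\log N)^2}$.

Now let $E_q(x)=\int k_x\,d\rho_N(qh)$ be the fields produced by the system \eqref{pic}. We claim that on $\mathcal G$,
\begin{equation}\label{induct}
\|E_q-\bar E_q\|_\infty\le C_2\delta\qquad\text{for all }qh\le T.
\end{equation}
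Here $C_2$ is a constant chosen below, and we assume $C_2\delta\le1$. Suppose that \eqref{induct} holds for all indices less than $q$. Since $M=L+1$, the sequence $E'=(E_1,\dots,E_{q-1},0,\dots,0)$ belongs to $\mathcal E$. Up to and including time $qh$, the positions of the spheres in the system \eqref{pic} are their positions in the prescribed field $E'$. Therefore
\begin{align*}
E_q(x)-\bar E_q(x)={}&\int k_x\,d(\rho_N^{E'}-\rho^{E'})(qh)+\int k_x\,(\rho^{E'}-\rho)(qh)\,dy\\
&+\int\big(k_x(y)-K(x-y)\big)\rho(qh,y)\,dy+\bar E(qh,x)-\bar E_q(x).
\end{align*}
The first term is at most $C_1\delta$ by \eqref{good}. The second is at most $C(\eps+h+TC_2\delta)$, by Theorem \ref{thm:field}(ii) applied at times increasing to $qh$. The third is at most $Cr|\log r|$ by \eqref{kernel}. The remaining difference is at most $Ch$, because $\partial_t\rho=-\int v\cdot\nabla_xf\,dv$ is bounded. Since $\eps\le\delta$, the sum is at most $(C_1+C+CTC_2)\delta$. If $CT\le1/2$ and $C_2=2(C_1+C)$, this proves \eqref{induct}.

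On $\mathcal G$, the whole sequence $E=(E_q)$ thus belongs to $\mathcal E$, with $\mu_t=\mu_t^E$ and $\eta(t)\le C\delta$. The theorem follows from \eqref{good} and Theorem \ref{thm:field}(ii).
\end{proof}

\subsection{Newton's equations in a generic external field}
\begin{proof}[Proof of Theorem \ref{thm:newton}]
Let $Z$ be the initial configuration. Since $F^{(k)}(0)\le f_0^{\otimes k}$ for all $k$,
\[
\EE\exp\Big(\frac\beta2\sum_i\jb{v_i}^2\Big)\le\exp\Big(N\int\big(e^{\beta\jb v^2/2}-1\big)f_0\,dz\Big)\le e^{CN}.
\]
Hence, for $C$ large, the event $\mathcal G_0=\{\sum_i\jb{v_i}^2\le CN\}$ has probability at least $1-e^{-N}$. On $\mathcal G_0$ we have $\sum_i|v_i(s)|\le CN$ for as long as the force is bounded by $M$.

\emph{Step 1: An estimate for each fixed field.} Let $E$ be continuous and uniformly Lipschitz in $x$. Put
\[
\tau(E)=T\wedge\inf\{s\ge0:\|E(s)\|_\infty\ge M\}.
\]
We turn $E$ into a prescribed field by freezing it after time $\tau(E)$, or by replacing it with $0$ if $\tau(E)=0$. The superscript $E$ will refer to this prescribed field. Let $\mathcal B$ be the set of pairs $(Z,E)$ with $Z\in\mathcal G_0$ for which one of the inequalities
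\begin{equation}\label{good2}
\sup_{s\le T}\|K_\eps*(\rho_N^E-\rho^E)(s)\|_\infty\le C_1\delta,\qquad \Big|\int\varphi\,d\mu_t^E-\int\varphi F^E(t)\,dz\Big|\le C_1\delta
\end{equation}
fails.

By Sobolev embedding, $\|K_\eps\|_{W^{1,\infty}}\le C\kappa$. On $\mathcal G_0$, the function $K_\eps*(\rho_N^E-\rho^E)$ is therefore $C\kappa$-Lipschitz in $(s,x)$. So it suffices to bound it by $C_1\delta/2$ on a net of $C(\kappa/\delta)^4\le CN^2$ points. If $C_1\delta\le1$, Theorem \ref{thm:field}(i) gives, for every $E$,
\begin{equation}\label{fixedE}
\PP\big(Z:(Z,E)\in\mathcal B\big)\le CN^2e^{-cC_1^2N\delta^2/\kappa}\le CN^2\exp\big(-cC_1^2\kappa^2\sigma^{-2}(\log N)^2\big).
\end{equation}

\emph{Step 2: Change of measure.} Now let $E=\sigma W+K_\eps*\rho_N$ be the total field in the system \eqref{newton}, and let $\tau=\tau(E)$. On $\mathcal G_0$ define
\[
g(s)=K_\eps*\rho_N(s\wedge\tau)\quad(0\le s\le T),\qquad g(s)=(1+s)g(0)\quad(-1\le s\le0).
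\]
Outside $\mathcal G_0$ put $g=0$. This process has values in $\mathcal H$, and it is adapted to the filtration generated by $Z$ and $W$. For $0<s<\tau$,
\[
\dot g(s)=-\frac1N\sum_i(v_i\cdot\nabla)K_\eps(\cdot-x_i).
\]
Hence $\int_{-1}^T\|\dot g\|_{\mathcal H}^2\,ds\le C\kappa^2$. The collisions do not enter this bound, because positions are continuous.

We regard $W$ as a cylindrical Wiener process in $\mathcal H$, and define
\[
d\widetilde\PP=\exp\Big(-\frac1\sigma\int_{-1}^T(\dot g,dW)_{\mathcal H}-\frac1{2\sigma^2}\int_{-1}^T\|\dot g\|_{\mathcal H}^2\,ds\Big)\,d\PP.
\]
Apply Girsanov's theorem conditionally on $Z$. Under $\widetilde\PP$, the configuration $Z$ still has the law \eqref{gc}, and $\widetilde E=\sigma W+g$ is independent of $Z$. Moreover $\widetilde\EE[(d\PP/d\widetilde\PP)^2]\le e^{C\kappa^2/\sigma^2}$. By the Cauchy--Schwarz inequality and \eqref{fixedE},
\[
\PP\big((Z,\widetilde E)\in\mathcal B\big)\le e^{C\kappa^2/\sigma^2}\,\widetilde\PP\big((Z,\widetilde E)\in\mathcal B\big)^{1/2}\le Ce^{-(\log N)^2},
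\]
once $C_1$ is large enough. On $\mathcal G_0$ the fields $E$ and $\widetilde E$ agree on $[0,\tau]$, so they define the same prescribed field. Thus \eqref{good2} holds for the true field $E$, outside an event of probability $Ce^{-(\log N)^2}$.

\emph{Step 3: Conclusion.} Assume that \eqref{good2} holds and that $\xi$ is admissible. On $[0,\tau]$, the trajectory of \eqref{newton} is the trajectory in the prescribed field, so $\rho_N=\rho_N^E$ there. Hence
\[
E-\bar E=K_\eps*(\rho_N^E-\rho^E)+K_\eps*(\rho^E-\rho)+(K_\eps-K)*\rho\qquad\text{on }[0,\tau].
\]
Since $\eps\le\delta$, Theorem \ref{thm:field}(ii) yields
\[
\|E(s)-\bar E(s)\|_\infty\le C\delta+C\int_0^s\|E(s')-\bar E(s')\|_\infty\,ds',\qquad s\le\tau.
\]
By Gronwall's lemma, $\|E-\bar E\|_\infty\le C\delta<1$ on $[0,\tau]$. As $M=L+1$, this forces $\tau=T$. Thus $\mu_t=\mu_t^E$ and $\eta(t)\le C\delta$, and we conclude by \eqref{good2} and Theorem \ref{thm:field}(ii).
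\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
The bound in Theorem \ref{thm:newton} is summable in $N$. So, for almost every admissible $\xi$, the conditional probabilities given $\xi$ are summable too. Applying this to a countable convergence determining family of test functions proves (i). If $\sigma\to0$, then $\sigma W$ is admissible with probability tending to $1$, and $\|f^\xi(t)-f^0(t)\|_{L^1}\le C\|\xi\|_\infty$ by Lemma \ref{lem:lwp}. This proves (ii).
\end{proof}

\section{Appendix}

We include proofs of two standard facts, in the form in which we used them.

\begin{lemma}\label{lem:lwp}
Assume \eqref{data}. For $T$ small and $\xi$ admissible, equation \eqref{VB} has a solution satisfying \eqref{fbound}. Moreover $|f^\xi-f^0|\le C\|\xi\|_\infty e^{-\beta|v|^2/2}$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be large and $T\le\beta/(2\vartheta)$, and put $\|g\|=\sup_{t\le T,x,v}e^{(\beta-\vartheta t)\jb v^2}|g|$. By conservation of energy, $\|\jb v^{-1}Q(g,g')\|\le C\|g\|\|g'\|$. Also $\partial Q(g,g')=Q(\partial g,g')+Q(g,\partial g')$ for each first derivative $\partial$ in $x$ or $v$.

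Let $(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)g=S$, with $4\beta\|E\|_\infty\le\vartheta$. Along characteristics, $G=e^{(\beta-\vartheta t)\jb v^2}|g|$ satisfies
\[
\dot G\le\jb v^2\Big(-\frac\vartheta2G+\|\jb v^{-2}S\|\Big).
\]
Hence
\begin{equation}\label{linear}
\|g\|\le\sup e^{\beta\jb v^2}|g(0)|+\frac2\vartheta\|\jb v^{-2}S\|.
\end{equation}

Let $\mathcal X$ be the set of continuous $g$ with $\|g\|+\|\nabla_{x,v}g\|\le4e^\beta A$. It is complete for the norm $\|\cdot\|$. Map $g\in\mathcal X$ to the solution $f$ of the linear equation with datum $f_0$, field $E=\xi+K*\int g\,dv$ and source $S=Q(g,g)$. Here $\|E\|_{W^{1,\infty}}\le C$, because $K\in L^1$. The derivatives $\nabla_xf$ and $\nabla_vf$ solve the same linear equation, with sources $\nabla_xS-\nabla_xE\cdot\nabla_vf$ and $\nabla_vS-\nabla_xf$. By \eqref{linear}, the map preserves $\mathcal X$ when $\vartheta$ is large.

The difference of two images $f,f'$ has the source $S-S'-(E-E')\cdot\nabla_vf'$. By \eqref{linear} again, the map is a contraction for large $\vartheta$. The same estimate, with two different external fields, gives the last assertion.
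\end{proof}

\begin{lemma}\label{lem:flow}
Consider $n$ hard spheres with accelerations $G(t,X)$, where $G$ is continuous and uniformly Lipschitz in $X$. Then almost every trajectory on $[0,T]$ is regular, and the flow preserves Lebesgue measure.
\end{lemma}

\begin{proof}
We follow \cite{Alex}. Restrict to initial data with $|V|\le R$, so that all speeds stay bounded. The implied constants below depend on $n$, $\eps$, $R$ and $G$.

Divide $[0,T]$ into steps of length $\theta$. Call a pair \emph{close} if its distance is at most $\eps+O(\theta)$, with a constant so large that only close pairs can collide during one step. Call a state \emph{bad} if it has two different close pairs, or a close pair whose radial relative speed is less than $\theta^{1/2}$. The bad states have measure $O(\theta^{3/2})$.

Between collisions, the radial relative velocity of a close pair changes by $O(\theta)$ during a step. So, for small $\theta$, any other state undergoes at most one collision during the step, and this collision is not grazing. On these states the flow over one step is injective. It preserves measure, because the vector field is divergence free and \eqref{scat} preserves the flux measure. Hence the initial data that reach a bad state at the start of some step have measure $O(\theta^{1/2})$. It remains to let $\theta\to0$ and then $R\to\infty$.
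\end{proof}

\end{document}
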